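\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\mC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\WL}{WL}

\begin{document}
\title[Isomorphism of tournaments]{Antisymmetric coherent configurations and isomorphism of tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ and $T'$ be tournaments with $n$ vertices. It is proved that the
isomorphisms from $T$ onto $T'$ can be found deterministically in time
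$n^{O((\log\log n)^2)}$. This solves the problem of improving the bound
$n^{O(\log n)}$ obtained by Babai and Luks in 1983. The algorithm rests on a
theorem on point extensions of antisymmetric coherent configurations. Roughly
speaking, it says that $O((\log\log n)^2)$ points suffice to break such a
configuration into pieces of size at most $n^{1-\delta}$. The central step
is a Desargues-type argument for the matchings arising in these extensions.
\end{abstract}

\maketitle

\section{Introduction}
Recall that a tournament is a directed graph in which every two distinct
vertices are joined by exactly one arc. Its automorphism group has odd order
and hence is solvable~\cite{FT}. Using this fact, Babai and Luks~\cite{BL}
showed in 1983 that isomorphism of tournaments with $n$ vertices can be tested
in time $n^{O(\log n)}$. Improving this bound has been an open problem since
then, and one of the recognized obstacles to a polynomial-time graph
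isomorphism test, see~\cite{S17,GN,N26}. The goal of this paper is to reduce
the exponent from $O(\log n)$ to $O((\log\log n)^2)$.

\begin{theorem}\label{main}
Given tournaments $T$ and $T'$ with $n$ vertices, the set $\iso(T,T')$ can be
found by a deterministic algorithm in time $n^{O((\log\log n)^2)}$.
\end{theorem}

As usual, a nonempty set of isomorphisms is presented by one of its elements
and generators of the automorphism group. Faster tests were known for special
classes: schurian tournaments~\cite{P12}, $k$-spanning tournaments~\cite{APR},
tournaments of bounded twin width~\cite{GN} or VC dimension~\cite{RS}, and
tournaments with a forbidden subtournament~\cite{N26}. For arbitrary graphs,
the bound $n^{O(\log n)}$ was recently announced in~\cite{HJ}, improving that
of~\cite{B16}. We do not know whether the bound in Theorem~\ref{main} can be
made polynomial.

The Babai--Luks recursion has depth $\log n$, because fixing a vertex of a
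regular tournament only cuts it in half. We fix $\ell$ vertices at once and
pass to the corresponding extension of a multidimensional coherent
configuration (the terminology is explained in Section~\ref{scc}). Small fibers
and small quotients of this extension are handled recursively, after which
their elements can be fixed too. If this process never fixes all the vertices,
then it produces an object of the following kind.

\begin{definition}\label{tame}
Let $\cX_A$, where $A\subseteq\Omega$ and $|A|\le\ell$, be antisymmetric
$2\ell$-ary coherent configurations on a set $\Omega$ of $n$ points. They form
a $(K,\ell)$-tame family if
\begin{enumerate}
\item[\rm(T1)] $\cX_A\le\cX_B$ for $A\subseteq B$, and each point of $A$ forms
a fiber of $\cX_A$;
\item[\rm(T2)] the set of all $(a_1,\ldots,a_\ell,x,y,x',y')$ such that $(x,y)$
and $(x',y')$ lie in one basis relation of $\cX_{\{a_1,\ldots,a_\ell\}}$ is
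definable in $\cX_\varnothing$;
\item[\rm(T3)] $\cX_A$ has at most $K$ fibers, each of size $1$ or at least $n/K$;
\item[\rm(T4)] on a basis relation of $\cX_A$, every definable equivalence with
at most $K^2$ blocks has only one block;
\item[\rm(T5)] $\cX_\varnothing$ is homogeneous, and its irreflexive basis
relations have valency at least $n/K$.
\end{enumerate}
\end{definition}

Theorem~\ref{main} is deduced from the next statement, the proof of which uses
no group theory.

\begin{theorem}\label{notame}
There are positive constants $\delta$, $c_0$, and $n_0$ such that no
$(n^\delta,\ell)$-tame family exists if $n\ge n_0$ and $\ell\ge c_0(\log\log n)^2$.
\end{theorem}

In an antisymmetric coherent configuration, some union of basis relations is a
tournament. Therefore, Theorem~\ref{main} and Miller's theorem
(Theorem~\ref{miller} below) have the following consequence.

\begin{corollary}
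The color-preserving isomorphisms between two arc-colored tournaments, or between
two colored antisymmetric coherent configurations, on $n$ points can be found in
time $n^{O((\log\log n)^2)}$.
\end{corollary}

The idea behind Theorem~\ref{notame} is due to Chen and
Ponomarenko~\cite{CP}, see also~\cite{HKP}. They find matchings in a point
extension, and obtain identities between their products from a Desargues-type
configuration, the auxiliary points of which exist by counting. In~\cite{CP},
the matchings exist because the valencies are small, and the identities yield
automorphisms. Here the valencies are large and the matchings have to be
constructed. The identities then yield a symmetric basis relation, which is
impossible, unless a certain relation splits (Lemma~\ref{desargues}). One
splitting of the right kind forces the number of fibers to grow very fast.

Several other ideas are borrowed. Halving in antisymmetric configurations
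is used for polynomial factorization in~\cite{E94,IKS}. Fixing small sets under
the control of a group occurs in~\cite{APR,GN,N22}. Our generic tuples are modeled
on independence in finite structures with few types~\cite{CH}, and
Lemmas~\ref{angle} and~\ref{trivial} were suggested by the commutation of
projections in~\cite{ChH}. Deriving quasirandomness from large multiplicities is
standard~\cite{G08}, and the function $f$ in Lemma~\ref{orth} is a dual function in
the spirit of~\cite{GT}.

Sections~\ref{scc} and~\ref{stame} contain the basic facts on coherent
configurations and tame families. In Section~\ref{smult}, we show that all
nontrivial multiplicities in a tame family are large. The matchings are constructed
and studied in Section~\ref{smatch}. Theorems~\ref{notame} and~\ref{main} are
proved in Sections~\ref{sproof} and~\ref{salg}, respectively.
\medskip

{\bf Notation.}
The set $\Omega$ has $n$ elements, and logarithms are to base~$2$.

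For $r\subseteq\Omega^2$, we write $r^*$ for the converse relation and $xr$ for
the set of all $y$ with $(x,y)\in r$. The indicator of a set $P$ is $1_P$.

The union of a set $A$ and the entries of a tuple $e$ is written $Ae$.

The symbol $\E$ denotes the mean value. Unless stated otherwise, its variables run
independently over~$\Omega$.

The Euclidean norm of a vector and the Hilbert--Schmidt norm of an operator are
denoted by $\|\cdot\|$, and the operator norm by $\|\cdot\|_\op$. Vectors of
$\mC^{\Omega^2}=\mC^\Omega\otimes\mC^\Omega$ are also treated as matrices.

\section{Coherent configurations}\label{scc}

\subsection{Main definitions}
Let $m\ge 12$ and let $\cX$ be a partition of $\Omega^m$. A function of at most
$m$ variables is {\it definable} in $\cX$ if, as a function on $\Omega^m$, it is
constant on each part. A set is definable if so is its indicator. We call $\cX$ an
{\it $m$-ary coherent configuration} (cf.~\cite{B16}) if
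\begin{enumerate}
\item[(C1)] the equality relation is definable,
\item[(C2)] $f(x_{\pi(1)},\ldots,x_{\pi(m)})$ is definable for every definable $f$
and every mapping $\pi$ of $\{1,\ldots,m\}$ to itself,
\item[(C3)] $\sum_zf(x_1,\ldots,x_{m-1},z)$ is definable for every definable $f$.
\end{enumerate}
Thus, whatever is obtained from definable functions by pointwise operations, limits,
and counting, using at most $m$ variables, is definable. We write $\cX\le\cY$ if
$\cY$ refines~$\cX$.

The minimal nonempty definable subsets of $\Omega^k$ are called {\it $k$-classes}.
For $k=1$ and $k=2$, they are the {\it fibers} and the {\it basis relations} of a
coherent configuration in the ordinary sense. A coordinate projection of a class
is a class, and all its elements have equally many preimages. In particular, the
blocks of a definable equivalence on a class are of equal size. A point forming a
fiber may be substituted into a definable function. The {\it density} of a basis
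relation $r\subseteq P\times Q$, where $P$ and $Q$ are fibers, is
$\rho(r)=|r|/(|P||Q|)$.

The configuration is {\it homogeneous} if it has one fiber, and {\it discrete}
if it has $n$ fibers. It is {\it primitive} if it is homogeneous and all its
irreflexive basis relations are connected. It is {\it antisymmetric} if $r\ne r^*$
for every irreflexive basis relation~$r$. The last property is inherited by refinements.

\subsection{Definable subspaces}
An operator between two of the spaces $\mC^{\Omega^k}$, $k\le 4$, is definable if so
is its matrix. A subspace is definable if so is the orthogonal projection onto
it. Products, adjoints, partial traces, images, and eigenspaces of definable
operators are definable.

A minimal nonzero definable subspace is {\it irreducible}; it is {\it trivial} if it
is spanned by a definable vector. Every definable subspace is an orthogonal sum of
irreducible ones, and a nontrivial irreducible subspace is orthogonal to all
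definable vectors. Two definable subspaces are {\it isomorphic} if a definable
operator maps one bijectively onto the other. Schur's lemma holds: a definable
operator on an irreducible subspace is scalar, and a definable operator between two
irreducible subspaces is a multiple of an isometry.

We often use the following observation. If all irreducible subspaces of a definable
space $W$ have dimension at least $D$, and $H$ is a positive semidefinite definable
operator on $W$, then
\begin{equation}\label{trace}
\|H\|_\op\le(\tr H)/D.
\end{equation}

\subsection{Antisymmetric configurations}
In this subsection, $\cX$ is antisymmetric. The next two lemmas are the counterparts of
classical facts on characters of groups of odd order, cf.~\cite{Hi}. We use Frame's
theorem (see \cite{W,Ha}): for an association scheme of degree $v$ and rank $t$, with
valencies $n_s$ and multiplicities $m_\chi$, the number
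$v^t\prod_sn_s/\prod_\chi m_\chi^{\chi(1)^2}$ is an integer.

\begin{lemma}\label{odd}
Let $k\le 2$. Every $k$-class has odd size. No nontrivial irreducible subspace
$U\subseteq\mC^{\Omega^k}$ is isomorphic to its complex conjugate $\overline U$.
\end{lemma}
\begin{proof}
Let $P$ be a $k$-class. The classes contained in $P\times P$ form an antisymmetric
scheme on $P$, and some union of them is a tournament. This tournament is regular on
$P$, and also on the neighborhood of an element in any relation of the scheme.
Hence $|P|$ and all valencies are odd. By Frame's theorem, so are the
multiplicities, that is, the dimensions of the irreducible subspaces of $\mC^P$.

We may assume that $U\subseteq\mC^P$. Transposition has trace $1$ on the adjacency
algebra, since it fixes just one basis matrix. It permutes the simple components, and
preserves those belonging to self-conjugate irreducible subspaces $U'$. Such a
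component acts on the first factor of its isotypic space $\mC^s\otimes U'$.
Transposition on it is the adjoint with respect to a nondegenerate form $B_1$ on
$\mC^s$, and has trace $s$ or $-s$ according as $B_1$ is symmetric or alternating.
The standard symmetric form on the isotypic space equals $B_1\otimes B_2$ with $B_2$
nondegenerate. As $\dim U'$ is odd, $B_2$ is not alternating, and so $B_1$ is
symmetric. Thus every preserved component contributes a positive trace, and only the
trivial one is preserved.
\end{proof}

\begin{lemma}\label{square}
Let $U\subseteq\mC^\Omega$ be irreducible. There is an irreducible
$Z\subseteq\sym^2U$ whose orthogonal complement in $\sym^2U$ is isomorphic to
$\Lambda^2U$; in particular, $\dim Z=\dim U$. For every coherent configuration
$\cY\ge\cX$, the spaces of $\cY$-definable vectors of $Z$ and of $U$ have equal dimensions.
\end{lemma}
\begin{proof}
Let $X\subseteq\mC^{\Omega^k}$ be definable, $k\le2$, and let $X=\bigoplus X_i$ with
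irreducible $X_i$. By Lemma~\ref{odd}, $X_i\otimes X_i$ contains a nonzero definable
vector only if $X_i$ is trivial. Therefore, the trace of the flip on the definable
vectors of $X\otimes X$ equals the dimension of the space of definable vectors of $X$.

For $X=U\otimes\overline U$, this dimension is $1$. The definable vectors of
$X\otimes X$ are then the definable operators on $U\otimes U$, and the flip is the
conjugation by the flip of $U\otimes U$. Its trace is $\sum_Y(s_Y-l_Y)^2$, where
$s_Y$ and $l_Y$ count the summands of type $Y$ in $\sym^2U$ and $\Lambda^2U$. As
$\dim\sym^2U-\dim\Lambda^2U=\dim U$, the first statement follows. For the second,
apply the first paragraph to $X=U$ in $\cY$.
\end{proof}

Let $\cX$ be also homogeneous. Choose a definable tournament and denote by $T$ its
skew-symmetric matrix with off-diagonal entries $\pm1$. This matrix annihilates the
constants and has rank $n-1$, as is seen modulo $2$. The partial isometry $M$ in its
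polar decomposition is real and definable, and
\begin{equation}\label{M}
M^{\top}=-M,\qquad MM^{\top}=I-J/n,
\end{equation}
where $J$ is the all-one matrix.

\section{Tame families}\label{stame}

\subsection{Conventions}
In Sections~\ref{stame}--\ref{sproof}, we fix a $(K,\ell)$-tame family with
$K=n^\delta$ and $\ell\ge c_0(\log\log n)^2$, and derive a contradiction. Here
$\delta$ is small, and $c_0$ and $n$ are large. All implied constants are absolute. A
quantity is {\it negligible} if its modulus is at most $K^{O(1)}n^{-c}$ for an absolute
constant $c>0$, and $\approx$ means equality up to a negligible quantity. Only
finitely many such constants occur. Hence $\delta$ can be chosen so that every
negligible quantity below is much smaller than each power $K^{-O(1)}$ with which it
is compared.

The prefix $A$ in ``$A$-definable'', ``$A$-fiber'', etc., refers to $\cX_A$. A fiber
is {\it large} if it is not a singleton. Denote by $u_A$ the number of large
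$A$-fibers, by $S_A$ the union of the other $A$-fibers, and by $\Pi_A$ the operator
of averaging over the $A$-fibers. By~(T2), $\Pi_{Ae}(x,y)$ is an $A$-definable
function of $(e,x,y)$.

A {\it conjugate} of a tuple, or of an enumerated set, is an element of its class in
$\cX_\varnothing$; a random conjugate is chosen uniformly. By (T2), conjugates share
all properties expressed in terms of the fibers and basis relations of the
configurations indexed by their subtuples.

\subsection{Generic tuples}
A tuple $(x_1,\ldots,x_j)$ is {\it generic over $A$} if
$x_i\notin S_{Ax_1\ldots x_{i-1}}$ for all $i$. This property is $A$-definable, and it
implies genericity over every subset of $A$.

\begin{lemma}\label{generic}
Let $j=O(1)$ and $|A|+j\le\ell$. At most $jKn^{j-1}$ tuples of length $j$ are not
generic over $A$. A tuple is generic if and only if its $A$-class has at least
$(n/K)^j$ elements. In particular, genericity does not depend on the order of the entries.
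\end{lemma}
\begin{proof}
The first statement follows from (T3). Suppose that $(x_1,\ldots,x_i)$ is generic. The
points $z$ for which $(x_1,\ldots,x_{i-1},z)$ lies in its class form a set containing
a large $Ax_1\ldots x_{i-1}$-fiber. This gives the lower bound by induction. The
converse holds because $jKn^{j-1}<(n/K)^j$.
\end{proof}

The relation $y\in S_{Ax}$ on $\Omega\setminus S_A$ is $A$-definable, reflexive, and
symmetric, and it has valency at most $K$. Its square has valency at most $K^2$ and so
contains no generic pair. Thus it is an equivalence. Its blocks are called the
{\it $A$-cells}, and the maximal size of an $A$-cell is denoted by $h_A$. Two points outside
$S_A$ form a generic pair exactly when they lie in distinct cells. By (T5),
$h_\varnothing=1$.

Let $T$ and $M$ be the matrices of Section~\ref{scc} for $\cX_\varnothing$. The rows of
$M$ have norm at most $1$, so (T5) gives $M(x,y)^2\le K/n$ for all $x,y$.

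\begin{lemma}\label{support}
If $v\ne0$, then $v$ and $Mv$ are not supported on a common set of at most $K$ points.
Consequently, $|S_A|\le u_A$.
\end{lemma}
\begin{proof}
Otherwise $(1-K/n)\|v\|^2\le\|Mv\|^2\le K^3\|v\|^2/n$, which is false. Hence restricting
$Mv$ to $\Omega\setminus S_A$ embeds $\mC^{S_A}$ in the span of the indicators of the large
$A$-fibers.
\end{proof}

\section{Multiplicities in a tame family}\label{smult}

\subsection{Main statement}
Denote by $d_k$ the least dimension of a nontrivial $A$-irreducible subspace of
$\mC^\Omega$ with $|A|\le k$. Clearly, $d_k$ does not increase with $k$.

\begin{theorem}\label{mult}
$d_k\ge n^{1/10}$ for all $k\le\ell/2$.
\end{theorem}

The proof is given in Subsection~\ref{pmult}, after three lemmas. In these lemmas,
$|A|\le\ell-40$. If $U$ is $A$-definable and $B\supseteq A$, then $U_B$ denotes the
space of $B$-definable vectors in $U$.

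\subsection{Angles}
Let $U\subseteq\mC^\Omega$ be a nontrivial $A$-irreducible subspace, and let $q_b$ be the
projection of $U$ onto $U_{Ab}$. It is the restriction of $\Pi_{Ab}$ and so depends
$A$-definably on $b$. In particular, for fixed $b$, the operator $q_bq_cq_b$ depends
only on the $Ab$-fiber of $c$.

\begin{lemma}\label{angle}
If $(b,c)$ is generic over $A$, then $\|q_bq_c\|_\op\le1/2$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the maximum of this norm over the generic pairs. It is attained on a
whole basis relation $r$.

Suppose that $\lambda=1$. Then $I(b,c)=U_{Ab}\cap U_{Ac}$ is nonzero for $(b,c)\in r$.
It does not change when $c$ moves in its $Ab$-fiber, or $b$ moves in its $Ac$-fiber.
So the blocks of the definable equivalence $I(b,c)=I(b',c')$ on $r$ have at least
$n^2/K^2$ elements. By (T4), $I(b,c)$ is constant on $r$. Hence it is $A$-definable
and equals $U$. Thus all functions in $U$ are constant on the $Ab$-fibers, and the
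equivalence ``all functions in $U$ agree at $x$ and $y$'' has at most $K$ blocks. By
(T4) again, these functions are constant on the $A$-fibers, a contradiction.

Suppose that $1/2<\lambda<1$. There are a point $b\notin S_A$, a large $Ab$-fiber $Q$, and a unit
vector $v\in U_{Ab}$ such that for all $c\in Q$,
$$
q_cv=\lambda^2v+w_c,\qquad w_c\perp U_{Ab},\qquad\|w_c\|^2=\lambda^2-\lambda^4.
$$
The mean of $w_c$ over $Q$ is $Ab$-definable and hence zero. By Markov's inequality,
some tuple $e=(c_1,\ldots,c_{32})\in Q^{32}$, generic over $Ab$, satisfies
$\|\sum w_{c_i}\|^2\le64(\lambda^2-\lambda^4)$. The vector $\zeta=\sum q_{c_i}v$ is
$Ae$-definable, and the angle $\theta$ between $\zeta$ and $U_{Ab}$ satisfies
$$
\sin^2\theta\le\frac{1-\lambda^2}{16\lambda^2}<\frac{1-\lambda}2.
$$
The angle is the same for every $b'$ in the $Ae$-fiber of $b$. This fiber is large, so
we may take $(b,b')$ generic over $A$. Then
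$\|q_bq_{b'}\|_\op\ge\cos2\theta>\lambda$, a contradiction.
\end{proof}

Let $P$ be an $A$-fiber on which $U$ does not vanish; it is large. For $b\in P$, let
$v_b\in U_{Ab}$ be the normalized projection of $1_{\{b\}}$ to $U$. Taking one point
from each cell meeting $P$, we get at least $n/K^2$ unit vectors at mutual distances
at least~$1$. Comparing volumes gives $3^{2\dim U}\ge n/K^2$. Thus,
\begin{equation}\label{log}
d_k\ge\tfrac14\log n,\qquad k\le\ell-40.
\end{equation}

\begin{lemma}\label{pairs}
A nontrivial $A$-irreducible subspace $X\subseteq\mC^{\Omega^2}$ has dimension at least
$d_{|A|+1}$.
\end{lemma}
\begin{proof}
Suppose not. For each $x$, the rows $f(x,\cdot)$, $f\in X$, form an $Ax$-definable
space of dimension less than $d_{|A|+1}$. Hence they are constant on the $Ax$-fibers,
and the same holds for the columns. As in the previous proof, (T4) shows that every
$f\in X$ is constant on each generic basis relation. Being orthogonal to the definable
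vectors, $f$ vanishes there.

For $x\in S_A$, the rows $f(x,\cdot)$ form the image of $X$ under an $A$-definable
operator. This image is too small to be nontrivial and irreducible, so it is zero.
For $x\notin S_A$, the row $f(x,\cdot)$ is supported on $S_{Ax}$. The same is true for
$fM$, since $XM$ is zero or isomorphic to $X$. By Lemma~\ref{support}, $f=0$, a
contradiction.
\end{proof}

\subsection{Definable vectors}
We keep the notation $U$ and $q_b$.

\begin{lemma}\label{trivial}
Let $N=\dim U\le n^{1/10}$ and $N\le\kappa\,d_{|A|+1}$. Then $\dim U_{Ab}\le44\kappa^2$
for all $b\notin S_A$.
\end{lemma}
\begin{proof}
Let $b$ and $c$ run over one large $A$-fiber. The number $a=\dim U_{Ab}$ is constant
on it, and $\E q_b=a/N$ by Schur's lemma. Take $Z$ from Lemma~\ref{square} and let
$\pi$ be the projection onto $Z$. Both partial traces of $\pi$ equal the identity of
$U$, whence
\begin{equation}\label{isom}
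\|(X\otimes1)\pi\|=\|X\|\quad\text{for every operator $X$ on $U$.}
\end{equation}
The orthogonal complement $W$ of $U_{Ab}$ in $U$ has at most $\kappa$ irreducible
summands over $Ab$. Therefore,
$$
(U\otimes U)_{Ab}=(U_{Ab}\otimes U_{Ab})\oplus(W\otimes W)_{Ab},\qquad
\dim(W\otimes W)_{Ab}\le\kappa^2.
$$
Since $\dim Z_{Ab}=a$, the projection $z_b$ onto $Z\cap(U_{Ab}\otimes U_{Ab})$ has rank
between $a-\kappa^2$ and $a$. It follows that $\E z_b\le a/N$ and
$$
(q_b\otimes1)\pi=z_b+\Delta_b,\qquad\|\Delta_b\|^2=a-\rk z_b\le\kappa^2,
$$
and similarly for $(1\otimes q_b)\pi$. Now
$$
(q_bq_c\otimes1)\pi=z_bz_c+\Delta_bz_c+(q_b\otimes1)\Delta_c,
$$
and each of the last two terms has mean square norm at most $\xi^2=\kappa^2a/N$. So
$(q_bq_c\otimes1)\pi$ is within $2\xi$ of $z_bz_c$ in the root mean square. In the same
way, $(q_cq_b\otimes1)\pi$ is within $2\xi$ of $z_cz_b$, and $(q_b\otimes q_c)\pi$ is
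within $2\xi$ of both products. By~\eqref{isom},
$$
\E\|q_bq_c-q_cq_b\|^2\le64\kappa^2a/N.
$$
On the other hand, for a generic pair, Lemma~\ref{angle} gives
$$
\|q_bq_c-q_cq_b\|^2=2\tr(q_bq_c)-2\tr((q_bq_c)^2)\ge\tfrac32\tr(q_bq_c).
$$
The mean of $\tr(q_bq_c)$ is $a^2/N$, and the nongeneric pairs contribute at most
$aK^2/n$ to it. Thus $a\le43\kappa^2+K^2N/n\le44\kappa^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{mult}}\label{pmult}
Suppose that the theorem is false. Let $\varepsilon>0$ be a small absolute constant and
$t=2\lceil\log\log n\rceil+4$. By~\eqref{log}, the inequality
$d_{k+t}<d_k^{1-\varepsilon}$ can hold for only $O(\log\log n)$ consecutive terms of
the progression $k=\lfloor\ell/2\rfloor+it$. Hence there is $k\le\ell-t-40$ with
$$
d:=d_k<n^{1/10},\qquad d_{k+t}\ge D:=d/\kappa,\qquad\text{where }\kappa=d^\varepsilon.
$$
By~\eqref{log}, $d\to\infty$ with $n$, and $t\le\kappa$. Take $A_0$ with $|A_0|\le k$ and a
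nontrivial $A_0$-irreducible $V\subseteq\mC^\Omega$ of dimension $d$. Define $P$, $v_b$, and
$q_b$ as above for $U=V$, and put $q_b^\perp=1-q_b$. In this proof, $b,c,e$ run over $P$.
We have $\E v_bv_b^*=1/d$, and $a=\rk q_b\le44\kappa^2$ by Lemma~\ref{trivial}.
\medskip

{\it Step 1. For every operator $X$ on $V$ with zero trace,}
\begin{equation}\label{conc}
\E\|q_bXq_b\|^2\le\frac\lambda d\,\|X\|^2,\qquad\text{where }\lambda=d^{-1/5}.
\end{equation}
Put $\omega_{bc}=\|q_bq_c\|^2$ and $\mu=\E\omega_{bc}^2$. Note that
$\E_c\omega_{bc}=a^2/d$. Applying~\eqref{trace} to the $A_0b$-definable operator
$\E_c\omega_{bc}q_b^\perp q_cq_b^\perp$, we get
\begin{equation}\label{iso}
\E_c\,\omega_{bc}\|q_cq_b^\perp q_e\|^2\le a^4/(dD)\qquad\text{for all }b,e.
\end{equation}
The operator $H_c=\E_b\omega_{bc}q_cq_bq_c$ has trace $\mu$ and rank at most $a$. Thus,
\begin{equation}\label{lower}
\mu^2/a\le\E\tr(H_c^2)=\E\,\omega_{bc}\omega_{ce}\|q_bq_cq_e\|^2.
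\end{equation}
Let $(b,c)$ be generic over $A_0$, and put $\xi=\|q_bq_c^\perp q_e\|$ and
$\eta=\|q_cq_b^\perp q_e\|$. The identity
$$
q_cq_e=q_cq_bq_cq_e+q_cq_bq_c^\perp q_e+q_cq_b^\perp q_e
$$
and Lemma~\ref{angle} give $\frac34\sqrt{\omega_{ce}}\le\xi+\eta$, whence
$\omega_{ce}\le8\max(\xi^2,\eta^2)$. Moreover, $\|q_bq_cq_e\|^2$ is at most
$\omega_{ce}$ and at most $2\omega_{be}+2\xi^2$. Whichever of $\xi,\eta$ is larger, we obtain
$$
\omega_{ce}\|q_bq_cq_e\|^2\le8\omega_{ce}\xi^2+16\omega_{be}\eta^2.
$$
Substituting this in~\eqref{lower} and using~\eqref{iso} for both terms, we find that
$$
\mu^2/a\le24a^6/(d^2D)+a^3K^2/n,
$$
where the last term accounts for the nongeneric pairs. So $\mu\le\kappa^{O(1)}d^{-3/2}$.

The operator $\Phi:X\mapsto\E q_bXq_b$ is definable and positive semidefinite, and
$\tr(\Phi^2)=\mu$. It preserves the space of operators with zero trace, which contains no
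nonzero definable vector. By Lemma~\ref{pairs} and~\eqref{trace}, its norm on this
space is at most $\sqrt{\mu/D}\le\kappa^{O(1)}d^{-5/4}$. This proves~\eqref{conc}.
\medskip

By Lemma~\ref{square}, there is a definable self-adjoint operator $\Theta$ on
$V\otimes V$ which anticommutes with the flip $\sigma$ and satisfies $\Theta^2=1-\pi$,
where $\pi$ is a projection of rank $d$. Then $\tr\Theta=\tr(\sigma\Theta)=0$, and by
Schur's lemma the partial traces of $\Theta$ and $\sigma\Theta$ vanish. Put
$$
y=y_{bc}=\Theta(v_b\otimes v_c).
$$

{\it Step 2. With probability $1-o(1)$, the matrix $y$ satisfies
$\|y\|_\op\le d^{-1/25}$.}

Write $\Theta=\sum E_{ij}\otimes\Theta_{ij}$, where the $E_{ij}$ are matrix units on $V$.
The $\Theta_{ij}$ have zero trace, and $\sum\|\Theta_{ij}\|^2\le d^2$. By~\eqref{conc},
$$
\E\|(1\otimes q_c)y\|^2=\frac1d\sum_{i,j}\E\|q_c\Theta_{ij}v_c\|^2\le\lambda.
$$
The same argument applies to $\sigma\Theta$. Hence $y'=(q_c^\perp\otimes q_c^\perp)y$
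satisfies $\E\|y-y'\|^2\le2\lambda$.

Fix $c$ and put $W=q_c^\perp V$. Then $y'=Lv_b$ for an $A_0c$-definable contraction
$L:V\to W\otimes W$. The two partial traces of $LL^*$ have trace at most $d$. By~\eqref{trace},
their squared Hilbert--Schmidt norms are at most $\kappa d$. Write
$Lv=\sum L_iv\otimes w_i$ with an orthonormal basis $w_i$ of $W$, and put
$\cN(X)=\sum L_iXL_i^*$. Then $y'y'^*=\cN(v_bv_b^*)$. One of the partial traces is
$\cN(1)$, and the squared norm of the other is $\sum|\tr(L_i^*L_j)|^2=\|\cN\|^2$.
By~\eqref{conc}, the covariance operator of $v_bv_b^*$ has operator norm at most $\lambda/d$.
Therefore,
$$
\E_b\|y'\|_\op^4\le\E_b\|\cN(v_bv_b^*)\|^2\le
\|\cN(1/d)\|^2+\frac\lambda d\|\cN\|^2\le\frac\kappa d+\kappa\lambda.
$$
The assertion now follows from Markov's inequality.
\medskip

{\it Step 3. The contradiction.}
Let $A$ be obtained from $A_0$ by adding a generic tuple of length at most $t$, and let
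$W^A$ be the orthogonal complement of $V_A$ in $V$. It has at most $\kappa$ irreducible
summands. Hence the dimension $N_A$ of the algebra of $A$-definable operators on $W^A$
is at most $\kappa^2$. By Schur's lemma and the Cauchy--Schwarz inequality,
$\dim(W^A\otimes W^A)_A\le N_A$. Adding the points one at a time and applying
Lemma~\ref{trivial} to each summand, we also get $\dim V_A\le44t\kappa^3$. Thus,
\begin{equation}\label{close}
\text{every $z\in(V\otimes V)_A$ is within $\kappa^{O(1)}\|z\|_\op$ of
$(W^A\otimes W^A)_A$.}
\end{equation}

We have $\|y\|\le1$ and $\E\|y\|^2=1-1/d$, and the inner product of two independent
copies of $y$ has mean square at most $d^{-2}$. By Step~2 and~\eqref{close}, we can
therefore achieve $N_A\ge2$ with four points.

Next, we show that two more points square $N_A$. Choose a basis $X_i$ of the above
algebra with $\tr(X_k^*X_i)=d\,\delta_{ik}$, and extend the $X_i$ by zero to $V$.
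By~\eqref{trace}, $\|X_i\|_\op^2\le\kappa$. Put $y^{ij}=(X_i\otimes X_j)y_{bc}$. Then
$\langle y^{ij},y^{kl}\rangle$ is the value at $v_b\otimes v_c$ of the quadratic form of
$$
\Theta(X_k^*X_i\otimes X_l^*X_j)\Theta,
$$
an operator of norm at most $\kappa^2$. The mean of this value is
$\delta_{ik}\delta_{jl}+O(\kappa^2/d)$. By~\eqref{conc}, the variance of
$\langle Xv_b,v_b\rangle$ is at most $\lambda\|X\|_\op^2$ for every $X$. Applying this
in $b$ and then in $c$, we see that our value has variance at most
$2\lambda\kappa^4$. There are at most $\kappa^4$ vectors $y^{ij}$. So some pair $(b,c)$,
generic over $A$, satisfies the bound of Step~2 and makes their Gram matrix differ from
the identity by $o(\kappa^{-4})$ in each entry. By~\eqref{close} for $Abc$, their
projections to $(W^{Abc}\otimes W^{Abc})_{Abc}$ are linearly independent. Thus
$N_{Abc}\ge N_A^2$.

After $\lceil\log\log n\rceil$ such steps, $N_A\ge n>\kappa^2$, a contradiction.\qed

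\subsection{Quasirandomness}
From now until the end of Section~\ref{sproof}, all index sets have
$O((\log\log n)^2)$ points, and $c_0$ is taken so large that they have at most $\ell/2$ points.

\begin{lemma}\label{mix}
Suppose that all the functions below are bounded by $K^{O(1)}$.
\begin{enumerate}
\item[\rm(a)] Let $f$ be an $A$-definable function on $\Omega^2$, and let $f_0$ be
obtained by averaging it over the products of $A$-fibers. Then for arbitrary $\varphi$ and $\psi$,
$$
\E f(x,y)\varphi(x)\psi(y)\approx\E f_0(x,y)\varphi(x)\psi(y).
$$
\item[\rm(b)] Let $A\subseteq B$, and let $e$ be a tuple of length $O(1)$ generic over
$B$. If $\varphi$ is a $B$-definable and $\psi$ an $Ae$-definable function on $\Omega$,
then $\E\,\varphi\psi\approx\E\,\varphi\,\Pi_A\psi$.
\item[\rm(c)] If a $\varnothing$-definable matrix is positive semidefinite and its
entries have mean $\mu$, then each off-diagonal entry is $\approx\mu$.
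\end{enumerate}
\end{lemma}
\begin{proof}
Put $D=n^{1/10}$. For (a), apply~\eqref{trace} to $(f-f_0)^*(f-f_0)$. This gives
$\|f-f_0\|_\op\le K^{O(1)}n/\sqrt D$.

For (b), put $\varphi_0=\varphi-\Pi_A\varphi$. The mean of $\Pi_{Ae'}$ over all tuples $e'$
is $A$-definable and has trace at most $K$. By~\eqref{trace}, the mean of
$\|\Pi_{Ae'}\varphi_0\|^2/n$ is negligible. This function of $e'$ is $B$-definable, so
by Lemma~\ref{generic} its value at $e$ is negligible too. It remains to note that
$\E\,\varphi_0\psi=\E\,(\Pi_{Ae}\varphi_0)\psi$.

For (c), subtract $\mu J$ from the matrix. By~\eqref{trace}, the result has squared norm
at most $K^{O(1)}n^2/D$. By (T5), each off-diagonal entry occurs in it at least $n^2/K$ times.
\end{proof}

\section{Matchings in point extensions}\label{smatch}

\subsection{Large cells}
We first show that the number of fibers grows rapidly as long as the cells are small.

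\begin{lemma}\label{coset}
Let $A\subseteq A'$, and let $R_1,\ldots,R_w$ be disjoint $A'$-definable subsets of
$\Omega\setminus S_A$, each of size at least $n/K$. Suppose that every $A$-cell meets at
most one of them, and in at most $k\le K$ points. Then there are points $b,x$ with
$u_{A'bx}\ge\frac14u_A\sqrt{w/k}$.
\end{lemma}
\begin{proof}
Let $I_P$ and $D_b$ be the diagonal matrices with diagonals $1_P$ and $T(b,\cdot)$. For
large $A$-fibers $P,Q$ and $1\le i\le w$, consider the $A'b$-definable matrix
$$
Y_{PiQ}=I_PMI_{R_i}D_bMI_Q.
$$
Matrices with distinct pairs $(P,Q)$ are orthogonal. With $X_P=M^\top I_PM$, we have
\begin{equation}\label{gram}
\frac1n\langle Y_{PiQ},Y_{PjQ}\rangle=
\frac1n\sum_{x\in R_i,\ z\in R_j}X_P(x,z)X_Q(x,z)T(b,x)T(b,z).
\end{equation}
The matrix $X_P$ is an $A$-definable positive semidefinite contraction. Hence
$X_P(x,z)^2\le K/n$ for pairs generic over $A$. Lemma~\ref{mix}(a) for the function
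$nM(x,y)^2$ shows that $X_P(x,x)\approx|P|/n$ for $x\notin S_A$.

By Lemma~\ref{mix}(c), the off-diagonal entries of $TT^\top/n$ are negligible. So the
$n$ functions $T(b,x)T(b,z)$ on $\Omega^2$ have negligible mutual correlations. By
Bessel's inequality, the contribution of the generic pairs to~\eqref{gram} has
negligible mean square in $b$. Thus, for all but a negligible fraction of the points $b$,
this contribution is negligible for all $P,Q,i,j$.

The other pairs lie inside cells and occur only for $i=j$. Put
$\mu=|P||Q||R_i|/n^3\ge K^{-3}$. Up to negligible terms, their contribution is at most
$k\mu$, and its mean in $b$ equals $\mu$. So it is at least $\mu/2$ with probability at
least $1/(3k)$. Consequently, for some $b$, at least $u_A^2w/(4k)$ of our matrices have
a diagonally dominant Gram matrix, and $\cX_{A'b}$ has at least that many basis relations.

On the other hand, the number of basis relations is at most the number of $A'b$-fibers
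times the maximal number of $A'bx$-fibers. By Lemma~\ref{support}, it is at most
$4\max_xu_{A'bx}^2$.
\end{proof}

\begin{lemma}\label{cells}
The following statements hold.
\begin{enumerate}
\item[\rm(a)] For every $A$, there is $B$ with $|B|\le|A|+O(\log\log n)$ and
$h_B\ge\max(2,u_A^{1/4})$.
\item[\rm(b)] If $|C|=O(\log\log n)$ and $\cX_C$ has a large fiber of size $\rho n$, then
there is $B$ with $|B|=O((\log\log n)^2)$ and $h_B\ge\rho^{-10}/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding a point of a large fiber increases $u_A$, because its out-neighbors and
in-neighbors halve that fiber. So we may start with $u_A\ge4^8$.

(a) By coherence, ``some cell meets both'' is an equivalence on the large $A$-fibers,
and its blocks have at most $h_A$ elements. Apply Lemma~\ref{coset} with $A'=A$ to one
fiber from each block. This gives $u_{Abx}\ge u_A^{3/2}/(4h_A)$, which is at least
$u_A^{9/8}$ if $h_A\le u_A^{1/4}$. Since $u_A\le K$, this step can be repeated only
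$O(\log\log n)$ times.

(b) Put $\eta=\rho^{10}$ and suppose that $h_A\le1/(8\eta)$. Let $z$ be a point of the
given fiber. Take ten independent random conjugates $(C_i,z_i)$ of $(C,z)$, and let $R$
be the intersection of the $C_i$-fibers of the points $z_i$. A point belongs to $R$ with
probability $\eta$. By Lemma~\ref{mix}(c), two distinct points belong to $R$ with
probability $\approx\eta^2$.

Let $R'$ consist of the points of $R\setminus S_A$ whose $A$-cell contains no other point of
$R$. For a large $A$-fiber $Q$, Chebyshev's inequality gives $|R\cap Q|=(1+o(1))\eta|Q|$ with
probability $1-o(1)$. The mean of $|(R\setminus R')\cap Q|$ is at most
$(1+o(1))\eta|Q|/8$. Hence, for some choice of the conjugates,
$|R'\cap Q|\ge\eta|Q|/2>K$ for at least half of the fibers $Q$. These sets $R'\cap Q$ are
definable over $A'=A\cup\bigcup C_i$, and so have at least $n/K$ points.
Lemma~\ref{coset} with $k=1$ gives $u_{A'bx}\ge u_A^{3/2}/6\ge u_A^{9/8}$. This step adds
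$O(\log\log n)$ points and can be repeated only $O(\log\log n)$ times.
\end{proof}

\subsection{A family of matchings}
By a {\it matching} we mean the graph of a bijection between two subsets of $\Omega$.

\begin{lemma}\label{family}
There are a set $A_1$ of size $O(\log\log n)$ and an $A_1$-class
$\Lambda\subseteq\Omega^3$ with the following properties. For $(b,x,v)\in\Lambda$, the pairs
$(b,x)$ and $(x,v)$ are generic over $A_1$, and each relation
$F_b=\{(x,v):\ (b,x,v)\in\Lambda\}$ is a matching.
\end{lemma}
\begin{proof}
Since $h_\varnothing=1$, Lemma~\ref{cells}(a) gives a set $A_0$ of size $O(\log\log n)$ and
a point $b$ with $h_{A_0}=1<h_{A_0b}$. Take distinct points $x,v$ in one $A_0b$-cell.
Then $(x,v)$ is generic over $A_0$. Also $b\notin S_{A_0}$, for otherwise the
equivalence formed by the $A_0b$-cells would be $A_0$-definable, and it is too small to
contain a generic pair. Thus $(b,x)$ is generic over $A_0$.

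Let $C$ be that one of the sets $A_0bx$, $A_0bv$ for which $k=|S_C|$ is larger, and let
$C'$ be a random conjugate of $C$. For distinct points $y,z$, the function
$\varphi(s)=T(s,y)T(s,z)$ has negligible mean by Lemma~\ref{mix}(c). The distribution of
a random pair of distinct points of $S_{C'}$ is a mixture of uniform distributions on
irreflexive basis relations of $\cX_\varnothing$. By Lemma~\ref{mix}(a), the average of
$\varphi$ over $S_{C'}$ has mean square at most $1/k$, up to a negligible term. If $y$ and
$z$ lie in one $C'$-fiber, this average equals $1$. So this event has probability at
most $1/k$, up to a negligible term.

Let $A_1$ be the union of $A_0$ and two independent random conjugates of $C$. With probability at
least $1-2(k-1)/k^2-o(1)\ge1/2-o(1)$, the $A_1$-fibers separate $v$ from the other points
of $S_{A_0bx}$, and $x$ from the other points of $S_{A_0bv}$. The probability that a
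pair is not generic over $A_1$ is an $A_0$-definable function of the pair with negligible
mean. Hence it is negligible for $(b,x)$ and $(x,v)$. For a suitable $A_1$, the class of
$(b,x,v)$ is therefore as required.
\end{proof}

We fix $A_1$ and $\Lambda$, and treat each $F_b$ as an $A_1b$-definable partial
mapping. Let $s_0$ and $\Omega_0$ be the projections of $\Lambda$ to the last two
coordinates and to the last coordinate. Every pair in $s_0$ belongs to the same number
$\nu$ of matchings $F_b$. Since $|\Lambda|\le n^2$, we have $1\le\nu\le K^2$.

\subsection{The Desargues configuration}
The following lemma is our form of the argument with special elements
in~\cite[Section~5]{CP}.

\begin{lemma}\label{desargues}
Let $A\supseteq A_1$, and let $P_1,P_2,P_3\subseteq\Omega_0$ be large $A$-fibers, not
necessarily distinct. For $i\ne j$, let $r_{ij}=r_{ji}^*\subseteq P_i\times P_j$ be generic
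basis relations of $\cX_A$. Then there are a triple $e=(b_1,b_2,b_3)$ generic over $A$ and
a large $Ae$-fiber $Y$, on which all $F_i=F_{b_i}$ are defined, such that the relations
$$
R_{ij}=\{(y,z)\in Y^2:\ (F_iy,F_jz)\in r_{ij}\}
$$
satisfy $|R_{ij}|/|Y|^2\approx\rho(r_{ij})$, and one of them contains at least two generic
basis relations of $\cX_{Ae}$.
\end{lemma}
\begin{proof}
Consider the quadruples $(x,v_1,v_2,v_3)$ with $(x,v_i)\in s_0$ and $(v_i,v_j)\in r_{ij}$
for all $i\ne j$. Applying Lemma~\ref{mix}(a) to the six conditions in turn, we see that
there are at least $n^4/K^{O(1)}$ of them. Hence at least as many quadruples
$(x,b_1,b_2,b_3)$ are such that the points $v_i=F_{b_i}x$ satisfy these conditions.

At most $4Kn^3$ of the latter quadruples are not generic over $A$. Let
$\{i,j,k\}=\{1,2,3\}$. For at most $2K\nu n^3$ of them, $(v_i,v_j)$ is not generic over
$Ab_ib_k$. Indeed, given $b_i$ and $b_k$, there are at most $2Kn$ such pairs; each
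determines $x$ and leaves $\nu$ choices for $b_j$. Fix a quadruple avoiding all these
exceptions, and let $Y$ be the $Ae$-fiber of $x$. Then $Y_i=F_iY$ is the $Ae$-fiber of $v_i$, and it
is large. The statement on $|R_{ij}|$ follows from Lemma~\ref{mix}(a).

The set of pairs $(v,w)\in r_{ij}$ with $(F_kF_i^{-1}v,w)\in r_{kj}$ is $Ab_ib_k$-definable
and contains $(v_i,v_j)$. So it contains the $Ab_ib_k$-class of this pair, which is
generic. By Lemma~\ref{mix}(a), this class has density at least $1/(2K)$ in
$Y_i\times Y_j$. It follows that
\begin{equation}\label{meet}
R_{ij}\cap R_{kj}\ \text{ contains a generic basis relation of }\cX_{Ae}.
\end{equation}
Suppose that each $R_{ij}$ contains only one generic basis relation $s_{ij}$. Then
$s_{ij}=s_{kj}$ by~\eqref{meet}. Since $R_{ji}=R_{ij}^*$, we also have $s_{ji}=s_{ij}^*$,
and hence $s_{ji}=s_{jk}$. Thus,
$$
s_{12}=s_{32}=s_{31}=s_{21}=s_{12}^*,
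$$
which contradicts the antisymmetry of $\cX_{Ae}$.
\end{proof}

\begin{corollary}\label{half}
Let $A\supseteq A_1$, and let $r\subseteq\Omega_0^2$ be a generic basis relation of $\cX_A$.
There are a $6$-tuple $e$ generic over $A$ and a generic basis relation
$r'\subseteq\Omega_0^2$ of $\cX_{Ae}$ with $\rho(r')\le0.51\rho(r)$.
\end{corollary}
\begin{proof}
In Lemma~\ref{desargues}, the mapping $F_1$ takes the basis relations in $Y^2$ to those in
$Y_1^2\subseteq\Omega_0^2$, preserving density and genericity. Apply the lemma with
$r_{12}=r$ and arbitrary $P_3,r_{13},r_{23}$. This gives a generic basis relation inside
one fiber, of density at most $(1+o(1))\rho(r)$. Now apply the lemma again with
$r_{12}$, $r_{13}$, and $r_{23}$ all equal to this relation.
\end{proof}

\section{Proof of Theorem~\ref{notame}}\label{sproof}

\subsection{Special tuples}
A single halving is far from enough. We use it to construct a function which splits the
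fibers once for every point of a set $S_B$.

\begin{definition}
Let $e\in\Omega^8$ and $C=Ae$. The tuple $(A,e,x,x',y,z)$ is special if
\begin{enumerate}
\item[\rm(S1)] $(e,x,x',y)$ and $(e,x,x',z)$ are generic over $A$,
\item[\rm(S2)] $x$ and $x'$ lie in one $Cy$-fiber, and $y$ and $z$ lie in one $Axx'$-fiber,
\item[\rm(S3)] $(x,z)$ and $(x',z)$ lie in distinct basis relations $r$ and $r'$ of $\cX_C$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{special}
There is a special tuple with $A=A_1$.
\end{lemma}
\begin{proof}
Put $A=A_1$. Consider the pairs $(a,a')$ generic over $A$ with $a'\in\Omega_0$, the large
$Aa$-fibers $Q\subseteq\Omega_0$, and the large $Aaa'$-fibers $Q'\subseteq Q$. Let
$\gamma\ge1/K$ be the minimum of $|Q'|/|Q|$.

Take data attaining the minimum and a point $b\in Q'$. The $Aab$-fiber $P$ of $a'$ is
large. Choose a large $Aab$-fiber $Q''\subseteq Q$. The relation
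$$
\{(v,w)\in P\times Q'':\ w\text{ and }b\text{ lie in one $Aav$-fiber}\}
$$
is $Aab$-definable, and the neighborhood of $a'$ in it is $Q'\cap Q''$. By
Lemma~\ref{mix}(b), its density in $P\times Q''$ is $\approx\gamma$. Apply
Corollary~\ref{half} to a generic basis relation contained in it. We obtain an
$8$-tuple $e$ generic over $A$ and a generic basis relation $r\subseteq\Omega_0^2$ of
$\cX_C$, where $C=Ae$, with $\rho(r)\le0.6\gamma$.

Take $(x,y)\in r$ and a point $x'\notin S_{Cxy}$ in the $Cy$-fiber of $x$. Now let $Q$,
$Q'$, and $Q''$ be the fibers of $y$ over $Ax$, $Axx'$, and $Cx$, respectively. Then
$Q''\subseteq Q\cap xr$. Since $x'$ is generic over $Cx$, Lemma~\ref{mix}(b) for the
inclusions $Ax\subseteq Cx$ and $C\subseteq Cx$ gives
$$
\frac{|Q'\cap Q''|}{|Q''|}\approx\frac{|Q'|}{|Q|}\ge\gamma
\quad\text{and}\quad
\frac{|x'r\cap Q''|}{|Q''|}\approx\rho(r)\le0.6\gamma.
$$
So there is a point $z\in Q'\cap Q''$ outside $x'r\cup S_{Cxx'}$, as required.
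\end{proof}

Given a special tuple, define the $C$-definable functions
$$
g=n^2\Bigl(\frac{1_r}{|r|}-\frac{1_{r'}}{|r'|}\Bigr),\qquad
G(s,s',\cdot)=\Pi_{Ass'}\bigl(g(s,\cdot)\,g(s',\cdot)\bigr).
$$
Both are bounded by $K^{O(1)}$, because $r$ and $r'$ are generic.

\begin{lemma}\label{orth}
$G(s,s',w)\approx0$ for every triple $(s,s',w)$ generic over $C$.
\end{lemma}
\begin{proof}
The function $f(s,w)=\E_{s'}G(s,s',w)g(s',w)$ is $C$-definable. Therefore,
$$
\E\,G^2=\E\,gf=f(x,z)-f(x',z).
$$
By Lemma~\ref{generic}, it suffices to show that this number is negligible. Put
$\Delta(w)=(f(x,w)-f(x',w))^2$, and let $Q$ be the $Axx'$-fiber containing $y$ and $z$.
The function $\Delta$ is constant on the $Cxx'$-fiber of $z$, which is a large subset of
$Q$. So we need only show that the mean of $\Delta$ on $Q$ is negligible.

Put $a_s(w)=G(x,s,w)-G(x',s,w)$. Then
$\Delta(w)=\E_{s,s'}a_s(w)a_{s'}(w)g(s,w)g(s',w)$. We compare $\Delta$ with
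$$
\Delta_1(w)=\E_{s,s'}\,a_s(w)a_{s'}(w)G(s,s',w).
$$
Up to negligible terms, we may restrict both means to the pairs $(s,s')$ generic over
$Cxx'$. For such a pair, $e$ is generic over $Axx'ss'$, and $1_Qa_sa_{s'}$ is definable
over the latter set. By Lemma~\ref{mix}(b) for $Ass'\subseteq Axx'ss'$ and the tuple $e$,
$$
\E_{w\in Q}\Delta(w)\approx\E_{w\in Q}\Delta_1(w).
$$
Next, the function $a_sa_{s'}G(s,s',\cdot)$ is $Axx'ss'$-definable. By Lemma~\ref{mix}(b)
for $Axx'\subseteq Cxx'$ and the tuple $(s,s')$, its means on $Q$ and on the $Cxx'$-fiber
of $y$ differ negligibly. As $\Delta_1$ is constant on that fiber,
$$
\E_{w\in Q}\Delta_1(w)\approx\Delta_1(y).
$$
Finally, $G(\cdot,\cdot,y)$ is $Cy$-definable, and $x,x'$ lie in one $Cy$-fiber. Hence
$s\mapsto a_s(y)$ has zero sum on each $Cy$-fiber, and $\Delta_1(y)\approx0$ by
Lemma~\ref{mix}(a).
\end{proof}

\subsection{Counting fibers}
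Fix the special tuple of Lemma~\ref{special}. Thus $|C|=O(\log\log n)$. Put
$\theta=|r|/n^2$.

\begin{lemma}\label{grow}
For every $B$, there is $B'$ with $|B'|\le|B|+20|C|$ such that $\cX_{B'}$ has at least
$\frac14(\theta|S_B|/h_C)^{20}$ fibers.
\end{lemma}
\begin{proof}
Put $S=S_B$. Take $20$ independent random conjugates of the special tuple. They are special,
and we mark their data by an index $i$. Let $B'=B\cup\bigcup C_i$. For $s\in S^{20}$, the function
$$
f_s(w)=\prod_ig_i(s_i,w)
$$
is $B'$-definable. Given $A_i$ and the other conjugates, $e_i$ is uniformly distributed
on a set of at least $(n/K)^8$ tuples. Hence, apart from an event of negligible
probability,
\begin{equation}\label{fresh}
e_i\ \text{ is generic over }\ B\cup A_i\cup\{v,v'\}\cup\bigcup_{j\ne i}C_j
\quad\text{for all $i$ and all }v,v'\in S.
\end{equation}

Let $N(s)$ be the fraction of points $w$ with $(s_i,w)\in r_i$ for all $i$. Then
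$\E f_s^2\ge N(s)$. Since $\cX_\varnothing$ is homogeneous,
$\E_w\Pr[(v,w)\in r_1]=\theta$ for every $v$. By Jensen's inequality, the expectation of
$\sum_sN(s)$ is
$$
\E_w\Bigl(\sum_{v\in S}\Pr[(v,w)\in r_1]\Bigr)^{20}\ge(\theta|S|)^{20}.
$$
Fix conjugates satisfying~\eqref{fresh} and $\sum_sN(s)\ge\frac12(\theta|S|)^{20}$. Then
at least $\frac14(\theta|S|)^{20}$ tuples $s$ have $N(s)\ge\theta^{20}/4$, and for these
$s_i\notin S_{C_i}$ for all $i$. We can select $\frac14(\theta|S|/h_C)^{20}$ or more of them so that,
for any two selected tuples $s\ne s'$, some pair $(s_i,s'_i)$ lies in distinct $C_i$-cells.

For such $s,s',i$, let $\varphi$ be the product of the factors of $f_sf_{s'}$ with
indices other than~$i$. By~\eqref{fresh}, Lemma~\ref{mix}(b), and Lemma~\ref{orth},
$$
\E f_sf_{s'}\approx\E\,\varphi\,G_i(s_i,s'_i,\cdot)\approx0.
$$
There are at most $K^{20}$ selected functions, and each has mean square at least
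$K^{-O(1)}$. Thus they are linearly independent, and the lemma follows.
\end{proof}

To complete the proof, let $\rho n$ be the least size of a large fiber over a set of at
most $|C|+1$ points. Then $\rho\le1/2$ and $\theta\ge\rho^2$. Moreover,
$h_C\le\max_x|S_{Cx}|\le1/\rho$ by Lemma~\ref{support}. A $B$-cell containing $x$ lies in
$S_{Bx}$. Therefore, Lemma~\ref{cells}(b) gives a set $B$ of size $O((\log\log n)^2)$ with
$$
\sigma:=|S_B|\ge\rho^{-6}\ge\max\bigl(64,(h_C/\theta)^2\bigr).
$$
By Lemmas~\ref{grow} and~\ref{support}, $u_{B'}\ge\sigma^{10}/8\ge\sigma^8$. By
Lemma~\ref{cells}(a), there is now a set $B''$ with
$$
|B''|\le|B|+O(\log\log n)\quad\text{and}\quad|S_{B''}|\ge\sigma^2.
$$
Repeating this step at most $\lceil\log\log n\rceil$ times, we obtain a set of $O((\log\log n)^2)$
points over which there are more than $K$ fibers. This contradicts (T3).\qed

\section{Proof of Theorem~\ref{main}}\label{salg}

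Let $\delta$ and $c_0$ be as in Theorem~\ref{notame}; we may assume that $\delta\le1/10$. Put
$$
L=n^{\delta/5},\qquad K=L^5,\qquad\ell=\lceil c_0(\log\log n)^2\rceil,\qquad m=2\ell.
$$
Tournaments of bounded order are treated by exhaustive search, so we assume that $n$ is large.

\subsection{Closures}
For a family $\cF$ of relations of arity at most $m$, let $\WL(\cF)$ be the coarsest
$m$-ary coherent configuration in which they are definable. It is computed by the
Weisfeiler--Leman method. First label each $m$-tuple by its equality pattern and the
members of $\cF$ containing it. Then repeatedly label each tuple by the classes of the
tuples obtained from it as in (C2), and by the sums in (C3) for the indicators of the
classes. For $|\cF|\le n^{O(m)}$, this takes time $n^{O(m)}$.

Let $P$ be a basis relation. A $4$-class $s\subseteq P\times P$ is called {\it coarse} if the
graph $(P,s)$ has more than one and at most $n/L$ connected components. The {\it closure}
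of a configuration is obtained as follows: add the components of all coarse classes as
new relations, apply $\WL$, and repeat until no coarse class remains. This takes at most
$n^2$ rounds. Taking for $s$ the equality on a reflexive basis relation, we see that
\begin{equation}\label{big}
\text{every fiber of a closure has size $1$ or more than $n/L$.}
\end{equation}

Let $T$ be a tournament on $\Omega$, and start with $\cX=\WL(\{T\})$. For $|A|\le\ell+3$,
define $\cX_A$ by induction on $|A|$ as the closure of $\WL(\cF)$. Here $\cF$ consists of
the classes of $\cX$, the singletons in $A$, and the classes of all $\cX_B$ with
$B\subsetneq A$. Consider the relation in (T2), and its $4$-ary analog for
$A=\varnothing$. If they are not both definable in $\cX$, add them to $\cX$, apply $\WL$,
and recompute all $\cX_A$. The whole process stops in time $n^{O(m)}$. It commutes with
isomorphisms of tournaments. By sorting the labels, the classes of the final
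configuration $\cX$ are numbered in an isomorphism-invariant way.

\begin{lemma}\label{discrete}
If $\cX$ is primitive, then some $\cX_A$ is discrete.
\end{lemma}
\begin{proof}
Suppose not. We verify that the $\cX_A$ with $|A|\le\ell$ form a $(K,\ell)$-tame family,
contrary to Theorem~\ref{notame}. Antisymmetry, (T1), and (T2) hold by construction.

Every irreflexive basis relation of $\cX$ has valency greater than $n/L$. Indeed, otherwise
\eqref{big} shows that the neighbors of a singleton fiber in this relation and its
converse are singleton fibers. By connectivity, $\cX_{\{a\}}$ would be discrete.

Take $M$ from~\eqref{M} for $\cX$. There is an irreflexive basis relation $r$ on which
$M(x,y)^2\ge1/n$. The graph $r\cup r^*$ is connected and has valency greater than $n/L$, so its
diameter is at most $3L$. For each ordered pair of points, distribute a unit weight
evenly over the shortest paths joining them. The total weight on an edge is a definable
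function and hence is constant. It is at most $3Ln^2/|r|\le3L^2$.

Let $|A|\le\ell+3$, and let $S$ be the union of the singleton fibers of $\cX_A$. As
$|\Omega\setminus S|>n/L$, at least $|S|n/(3L^3)$ edges join $S$ to its complement. So the
$S\times(\Omega\setminus S)$ submatrix of $M$ has squared norm at least $|S|/(3L^3)$. But
this submatrix is a contraction of rank at most $L$, because its rows are constant on the
fibers. Thus $|S|\le3L^4$, which together with~\eqref{big} proves (T3).

By (T1) and (T3), $\cX_A$ has at most $K^4$ classes of quadruples if $|A|\le\ell$. Hence
a definable equivalence with at most $K^2$ blocks on a basis relation $P$ contains a
$4$-class of valency at least $|P|/K^6$. This class has at most $K^6\le n/L$ components
and is not coarse. So it is connected, which proves (T4).

The equivalence formed by the fibers of $\cX_\varnothing$ is definable in $\cX$. By
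primitivity, $\cX_\varnothing$ is homogeneous. The union of its irreflexive basis
relations of valency at most $n/L$ is also definable in $\cX$. By~\eqref{big} and (T3) for
$\cX_{\{a\}}$, this union has valency at most $K<n/L$. Hence it is empty, and (T5) follows.
\end{proof}

\subsection{Majorants}
We use the following theorem of Miller~\cite{Mi}, in the form stated in~\cite{GN}.
By~\cite{FT}, it applies to groups of odd order.

\begin{theorem}\label{miller}
Given two hypergraphs, a solvable permutation group $\Gamma$ on the vertices of the first,
and a bijection $\vartheta$ between their vertex sets, the isomorphisms contained in
$\Gamma\vartheta$ can be found in polynomial time.
\end{theorem}

Let $I$ be the set of isomorphisms $T\to T'$ taking a given tuple $a$ to a given tuple $a'$.
We perform all constructions in parallel for $(T,a)$ and $(T',a')$; if their courses
differ, then $I=\varnothing$. Let $\cF$ and $\cF'$ be corresponding families so
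constructed. A {\it majorant} for $\cF$ is a set of bijections $\cF\to\cF'$ which contains
all those induced by $I$, and is either empty or a coset of a group of odd order. Given a majorant for
$\Omega$, one finds $I$ by applying Theorem~\ref{miller} to the action on pairs. Majorants
can be propagated by three rules.
\begin{enumerate}
\item[(M1)] Majorants for several families give one for their disjoint union, by taking
the direct product.
\item[(M2)] Suppose that the members of a family have distinct, invariantly defined labels,
which are subsets of $\cF\times\{1,\ldots,N\}$. Then a majorant for $\cF$ gives one for this
family. Indeed, apply Theorem~\ref{miller} to the hypergraph of labels and pass to the
action on its edges.
\item[(M3)] Suppose that each $s\in\cF$ has an invariantly defined tournament $Y_s$, and that the
isomorphisms between all of the $Y_s$ and $Y'_{s'}$ are known. Then a majorant for $\cF$
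gives one for the disjoint union of the vertex sets of the $Y_s$. Indeed, by
Theorem~\ref{miller}, keep the bijections $s\mapsto s'$ with $Y_s\cong Y'_{s'}$ for all $s$,
and lift them by all possible isomorphisms. The resulting group is an extension of a
product of automorphism groups of tournaments by a group of odd order.
\end{enumerate}
Each rule takes time polynomial in the size of its data.

\begin{lemma}\label{major}
Let $A$ be the set of entries of $a$, where $|A|\le\ell+3$. A majorant for the classes of $\cX_A$ can be
found in time $n^{O(m)}$, with $n^{O(m)}$ calls to the isomorphism algorithm for
tournaments with at most $n/L$ vertices.
\end{lemma}
\begin{proof}
The classes of $\cX$ and the entries of $a$ are numbered, so they have obvious majorants. By
induction on $|A|$ and (M1), we get a majorant for the family $\cF$ in the definition of
$\cX_A$. Each step of $\WL$ is covered by (M2), as is the selection of the coarse classes.

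Let $s\subseteq P\times P$ be coarse. Its components have equal size, which is odd by
Lemma~\ref{odd}. Make $\Omega^2$ into a tournament by comparing two pairs in $T$ at the
first coordinate where they differ. Joining two components in the direction of the majority
of the arcs between them, we get an invariantly defined tournament $Y_s$ with at most $n/L$
vertices. So (M3) gives a majorant for the components of all coarse classes. Together with (M1) and
(M2), this covers one round of the closure.
\end{proof}

\subsection{The algorithm}
Compute $\cX$ and all $\cX_A$ for both tournaments. Let $\tau(n)$ be the maximal running
time on at most $n$ vertices. There are three cases.

If $\cX$ has several fibers, of sizes $n_i$, find recursively the isomorphisms between the
subtournaments on equally numbered fibers. By (M1), we get a majorant for $\Omega$, and
hence $\iso(T,T')$. This takes time $\sum_i\tau(n_i)+n^{O(m)}$.

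If $\cX$ is homogeneous but not primitive, take its first disconnected irreflexive basis
relation. It has $k$ components of odd size $n/k$, where $3\le k\le n/3$. Apply the
algorithm to the majority tournaments on the components, and to all pairs of
subtournaments induced on the components. Then (M3) gives a majorant for $\Omega$. This takes
time $\tau(k)+4k^2\tau(n/k)+n^{O(m)}$.

If $\cX$ is primitive, choose by Lemma~\ref{discrete} a tuple $a$ for which $\cX_A$ is
discrete. For each of the at most $n^{\ell+3}$ tuples $a'$, Lemma~\ref{major} and (M2) give a
majorant for $\Omega$, and hence the set $I$. The union of these sets is $\iso(T,T')$. This
takes time $n^{O(m)}\tau(n^{1-\delta/5})$.

Put $p=c(\log\log n)^2$ with a sufficiently large constant $c$, and assume by induction that
$\tau(n')\le(n')^{p}$ for $n'<n$. The three bounds above are then at most
$$
(n-1)^p+n^{O(m)},\qquad(3^{-p}+4\cdot3^{2-p})n^p+n^{O(m)},\qquad n^{O(m)+(1-\delta/5)p},
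$$
respectively. Since $m=O((\log\log n)^2)$, each of them is at most $n^p$. This proves
Theorem~\ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{APR} V.~Arvind, I.~Ponomarenko, and G.~Ryabov, {\it Isomorphism testing of
$k$-spanning tournaments is fixed parameter tractable}, arXiv:2201.12312.

\bibitem{B16} L.~Babai, {\it Graph isomorphism in quasipolynomial time}, Proc. 48th STOC
(2016), 684--697.

\bibitem{BL} L.~Babai and E.~M.~Luks, {\it Canonical labeling of graphs}, Proc. 15th STOC
(1983), 171--183.

\bibitem{CP} G.~Chen and I.~Ponomarenko, {\it Coherent configurations associated with
TI-subgroups}, J. Algebra {\bf 488} (2017), 201--229.

\bibitem{CH} G.~Cherlin and E.~Hrushovski, {\it Finite Structures with Few Types},
Princeton University Press, 2003.

\bibitem{ChH} A.~Chevalier and E.~Hrushovski, {\it Piecewise interpretable Hilbert spaces},
arXiv:2110.05142.

\bibitem{E94} S.~Evdokimov, {\it Factorization of polynomials over finite fields in
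subexponential time under GRH}, Lecture Notes in Comput. Sci. {\bf 877} (1994), 209--219.

\bibitem{FT} W.~Feit and J.~G.~Thompson, {\it Solvability of groups of odd order}, Pacific
J. Math. {\bf 13} (1963), 775--1029.

\bibitem{G08} W.~T.~Gowers, {\it Quasirandom groups}, Combin. Probab. Comput. {\bf 17}
(2008), 363--387.

\bibitem{GT} B.~Green and T.~Tao, {\it The primes contain arbitrarily long arithmetic
progressions}, Ann. of Math. {\bf 167} (2008), 481--547.

\bibitem{GN} M.~Grohe and D.~Neuen, {\it Isomorphism for tournaments of small twin width},
TheoretiCS (2026), Article~4; arXiv:2312.02048.

\bibitem{HJ} M.~Hajiaghayi and M.~JafariRaviz, {\it Deterministic $n^{O(\log n)}$ graph
isomorphism algorithm via inherited decompositions}, arXiv:2611.01399.

\bibitem{Ha} A.~Hanaki, {\it Semisimplicity of adjacency algebras of association schemes},
J. Algebra {\bf 225} (2000), 124--129.

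\bibitem{Hi} D.~G.~Higman, {\it Coherent configurations. I}, Geom. Dedicata {\bf 4} (1975),
1--32.

\bibitem{HKP} M.~Hirasaka, K.~Kim, and I.~Ponomarenko, {\it Two-valenced association schemes
and the Desargues theorem}, Arab. J. Math. {\bf 9} (2020).

\bibitem{IKS} G.~Ivanyos, M.~Karpinski, and N.~Saxena, {\it Schemes for deterministic
polynomial factoring}, Proc. ISSAC (2009), 191--198.

\bibitem{Mi} G.~L.~Miller, {\it Isomorphism of graphs which are pairwise $k$-separable},
Inform. and Control {\bf 56} (1983), 21--33.

\bibitem{N22} D.~Neuen, {\it Hypergraph isomorphism for groups with restricted composition
factors}, ACM Trans. Algorithms {\bf 18} (2022).

\bibitem{N26} D.~Neuen, {\it FPT isomorphism test for $F$-free tournaments}, arXiv:2609.24804.

\bibitem{P12} I.~Ponomarenko, {\it Bases of schurian antisymmetric coherent configurations
and isomorphism test for schurian tournaments}, arXiv:1108.5645.

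\bibitem{RS} S.~Ra{\ss}mann and P.~Schweitzer, {\it Isomorphism of tournaments with bounded
VC dimension}, arXiv:2608.14486.

\bibitem{S17} P.~Schweitzer, {\it A polynomial-time randomized reduction from tournament
isomorphism to tournament asymmetry}, Proc. ICALP (2017); arXiv:1704.08529.

\bibitem{W} B.~Weisfeiler (ed.), {\it On Construction and Identification of Graphs}, Lecture
Notes in Math. {\bf 558}, Springer, 1976.

\end{thebibliography}
\end{document}
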